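\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{corollary}[subsubsection]{Corollary}

\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\G}{\Gamma}
\newcommand{\Lm}{\Lambda}
\newcommand{\Dl}{\Delta}
\newcommand{\dl}{\delta}
\newcommand{\te}{\theta}
\newcommand{\al}{\alpha}
\newcommand{\eps}{\varepsilon}
\newcommand{\inv}{^{-1}}
\newcommand{\one}{\mathbf 1}
\newcommand{\cI}{\mathcal I}
\newcommand{\cG}{\mathcal G}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\bq}{\mathbf q}
\newcommand{\bp}{\mathbf p}
\newcommand{\vol}{\operatorname{vol}}
\renewcommand{\Re}{\operatorname{Re}}
\numberwithin{equation}{section}

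\begin{document}
\title[Periods beyond the Weyl bound]{\bf Beyond the Weyl bound for periods of Maass forms in dimensions three and four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound the unipotent and hyperbolic Fourier coefficients of a fixed Maass form on an arbitrary finite volume hyperbolic manifold of dimension $d+1=3$ or $4$. At frequency $T$ the Hecke bound is $T^{d/2}$ and the analog of the Weyl bound is $T^{d/3}$. We obtain $T^{d/3-\dl}$ with $\dl>0$. The proof combines lattice points counting with cancellation in a bilinear sum of matrix coefficients. In dimension four these matrix coefficients are abnormally large on a subvariety, and an incidence bound shows that the lattice rarely comes close to it. No arithmetic is used.
\end{abstract}

\maketitle

\section{Introduction}
Reznikov and Su \cite{RS} showed that effective counting of lattice points, together with the asymptotics of matrix coefficients, gives non-trivial bounds on periods of Maass forms for every Fuchsian lattice. Their exponents are weaker than the Weyl exponent, which for surfaces is known by other means. In this paper we use the same two inputs in a different way. This allows us to reach the Weyl exponent in dimensions three and four, and to go below it.

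\subsection{Maass forms}
Let $d=2$ or $3$, let $\G$ be a lattice in the group $G$ of orientation preserving isometries of $\mathbb H^{d+1}$, and let $\phi$ be a Maass form on $\G\backslash\mathbb H^{d+1}$, cuspidal if $\G$ is not co-compact. We write its eigenvalue as $d^2/4+\lambda^2$. As in \cite{RS}, we assume that $\phi$ belongs to the principal series, that is, $\lambda\in\RR$. This leaves out finitely many eigenvalues.

\subsubsection{Fourier coefficients}
At a cusp we have the expansion
$$\phi(x,y)=\sum_{\xi\ne0}c_\xi\, y^{d/2}K_{i\lambda}(|\xi|y)e^{i\xi\cdot x},$$
where $\xi$ runs over a lattice in $\RR^d$. Along a closed geodesic there is a similar expansion, with coefficients $c_\chi$ indexed by characters. We define both in Section \ref{functionals}. In each case the squares of the coefficients of frequency at most $T$ have sum $O(T^d)$. This is the bound of Hecke at a cusp, and of M\"ollers and \O rsted \cite{MO} along a geodesic. It gives $O(T^{d/2})$ for a single coefficient. We prove
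\begin{equation}\label{intro}
|c_\xi|\ll|\xi|^{d/3-\dl},\qquad |c_\chi|\ll(1+|\chi|)^{d/3-\dl}
\end{equation}
for some $\dl=\dl(\G)>0$. Thus the exponent $1$ becomes $2/3-\dl$ for three-manifolds, and $3/2$ becomes $1-\dl$ for four-manifolds. For three-manifolds we allow all representations of the principal series and all characters of the complex torus.

For surfaces the exponent $1/3$ is due to Good \cite{Go} and Bernstein--Reznikov \cite{BR} at a cusp, and to Reznikov \cite{Re} for spherical coefficients (see also \cite{Ve}). The first power saving for Maass cusp forms on general lattices goes back to Sarnak \cite{Sa}. In dimensions three and four we know of no earlier bound with the exponent $d/3$ for a general lattice.

If $d=2$ and $\phi$ is a Hecke form on a congruence manifold, much better bounds are known for $c_\xi$. In this case $|c_\chi|^2$ is related to central $L$-values by Waldspurger's formula \cite{Wa}, and the exponents $1$ and $2/3$ correspond to the convexity and Weyl bounds. Gao, Li and Qi \cite{GLQ} recently proved the Weyl bound for archimedean twists of $\mathrm{GL}_2$ forms over imaginary quadratic fields of class number one. Over $\mathbb Q$, a sub-Weyl bound in the $t$-aspect is given in \cite{HMSS}. These two results concern geodesics joining cusps, which we do not treat, and their proofs are arithmetic.

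\subsubsection{The method}
We cut a test vector into small pieces and move each piece by an element of $\G$ which lowers its frequency. This imitates the Farey dissection of Jutila \cite{Ju} and Bombieri--Iwaniec \cite{BI}. We apply the Hecke bound once, to the sum of all the moved pieces. The square of the norm of this sum is a bilinear sum of matrix coefficients.

For a generic pair of pieces the matrix coefficient is given by stationary phase, and summing absolute values leads exactly to the exponent $d/3$. We get cancellation by an argument modeled on Vinogradov's method. A bilinear sum of this kind over separated sets was estimated by Bourgain and Rudnick \cite{BoR}. Our argument needs only a lattice points count with some power saving.

For $d=3$ there is a second obstacle at the same exponent. The critical points of the phase may form a circle, and the matrix coefficient is then much larger. We bound the number of such degenerate pairs by counting common neighbors, as in \cite{KST}, and gain a further power from the discreteness of $\G$.

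The saving $\dl$ is very small and we do not compute it. We obtain nothing in the eigenvalue aspect, and our count of degenerate pairs is too weak for $d\ge4$.

\section{Representation theory}\label{rep}
We view $G$ as the group of orientation preserving M\"obius transformations of $\RR^d\cup\{\infty\}$. Let $\iota x=x/|x|^2$, $n_zx=x+z$ and $\bar n_\te=\iota n_\te\iota$. Denote the two unipotent subgroups by $N$ and $\bar N$. Let $A=\RR_+\times SO(d)$ be the group of linear similarities. We write $|t|$ for the ratio of $t\in A$, and $a_y\in A$ for the dilation by $y>0$. Then
$$a_yn_za_y\inv=n_{yz},\qquad a_y\bar n_\te a_y\inv=\bar n_{\te/y},$$
and $A\bar N$ is the stabilizer of $0$. We denote by $R_x$ the reflection in $x^\perp$, so that $\iota'(x)=|x|^{-2}R_x$. We put $\one=(1,0,\dots,0)$, and identify $\RR^2$ with $\CC$.

Let $\mu$ be a unitary character of $A$. The corresponding representation of the principal series acts on $L^2(\RR^d)$ by
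$$\pi(g\inv)v(x)=\mu(g'(x))\,|g'(x)|^{d/2}\,v(gx).$$
Its space $V$ of smooth vectors contains the Schwartz space. Let $X=\G\backslash G$, with the invariant measure of mass one. An automorphic representation is an isometric $G$-map $v\mapsto\phi_v$ from $V$ to $L^2(X)$. We assume that its image is cuspidal if $X$ is not compact. Then each $\phi_v$ is smooth and bounded, $v\mapsto\phi_v(g)$ is continuous on $V$, and $\phi_v(gg')=\phi_{\pi(g')v}(g)$. Implied constants may depend on $\G$ and on the automorphic representation.

\subsection{The Hecke bound}
We use the following form of this bound (compare \cite{BR2}).

\begin{lemma}\label{hecke}
Let $\eps>0$ and $\Lm\ge1$. Let $u$ be supported in a fixed ball and satisfy $\|\partial^\al u\|_\infty\ll_\al\Lm^{d+|\al|}$ for all $\al$. Then, uniformly in $g\in G$,
$$|\phi_u(g)|\ll\Lm^{d/2+\eps}\|u\|_2+1.$$
\end{lemma}

\begin{proof}
Choose Schwartz functions $w_0$ and $w$, with $\hat w$ supported in an annulus, such that the functions $w_j=2^{jd}w(2^j\cdot)$, $j\ge1$, satisfy $\sum_{j\ge0}\hat w_j^2=1$. Up to a factor of modulus one, $w_j=2^{jd/2}\pi(a_{2^{-j}})w$. Hence $\sup|\phi_{w_j}|\ll2^{jd/2}$. Now
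$$u=\sum_j\int(w_j*u)(z)\,\pi(n_z)w_j\,dz,$$
so $|\phi_u(g)|\ll\sum_j2^{jd/2}\|w_j*u\|_1$. For $2^j\le\Lm^{1+\eps/2}$ we use $\|w_j*u\|_1\ll\|u\|_2$. For the other $j$ we use $\|w_j*u\|_1\ll_m\Lm^d(\Lm/2^j)^m$ with $m$ large.
\end{proof}

\section{Unipotent and hyperbolic periods}

\subsection{Equivariant functionals}\label{functionals}
Given a cusp, we conjugate $\G$ so that $\G\cap N$ is a lattice in $N$. Let $\xi\ne0$ be such that $n_z\mapsto e^{i\xi\cdot z}$ is trivial on it. An $N$-equivariant distribution on $\RR^d$ is unique up to a scalar. Hence there is $c_\xi\in\CC$ such that, for $v\in C_c^\infty(\RR^d)$,
\begin{equation}\label{uni}
\int_{(\G\cap N)\backslash N}\phi_v(n_z)e^{-i\xi\cdot z}dz=c_\xi\int v(x)e^{i\xi\cdot x}dx.
\end{equation}
For a Maass form this is the classical coefficient, up to a factor whose modulus does not depend on $\xi$.

Given a closed geodesic, we conjugate $\G$ so that $\G\cap A$ is co-compact in $A$. Let $\chi$ be a unitary character of $A$ trivial on $\G\cap A$. Thus $\chi(t)=|t|^{is}(t/|t|)^m$ if $d=2$, and $\chi(t)=|t|^{is}$, $m=0$, if $d=3$. We put $|\chi|=(s^2+m^2)^{1/2}$. We regard characters of $A$ as functions on $\RR^d\setminus0$ by means of $t\mapsto t\one$. Since $A$ is transitive on $\RR^d\setminus0$, there is $c_\chi\in\CC$ such that, for $v\in C_c^\infty(\RR^d\setminus0)$,
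\begin{equation}\label{hyp}
\int_{(\G\cap A)\backslash A}\phi_v(t)\overline{\chi(t)}\,dt=c_\chi\int v(x)\chi(x)\mu(x)|x|^{-d/2}dx.
\end{equation}
Both closed orbits carry the invariant measure of mass one. Our main result is the following.

\begin{theorem}\label{main}
Let $d\in\{2,3\}$ and let $\G\subset G$ be any lattice. There is $\dl>0$, depending only on $\G$, such that for every automorphic representation as in Section \ref{rep},
$$|c_\xi|\le C|\xi|^{d/3-\dl},\qquad|c_\chi|\le C(1+|\chi|)^{d/3-\dl}.$$
The constant $C$ depends on $\G$, the representation and the orbit, but not on $\xi$ or $\chi$.
\end{theorem}

\subsection{Test vectors}
Let $\Omega=\{|x-\one|\le1/2\}$. We consider the following phases on $\Omega$, where $e$ is a unit vector:
\begin{equation}\label{phases}
F(x)=e\cdot x;\qquad F(x)=\Re(e\log x)\ \ (d=2);\qquad F(x)=\pm\log|x|\ \ (d=3).
\end{equation}

\begin{proposition}\label{vector}
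There is $\dl=\dl(\G)>0$ with the following property. Let $h$ be a fixed smooth function supported in $|x-\one|\le1/4$, and let $v=he^{iTF}$ with $T\ge1$. Then
$$|\phi_v(g_0)|\ll T^{d/3-\dl},$$
uniformly for $F$ as in \eqref{phases} and for $g_0$ in a compact subset of $G$.
\end{proposition}

This implies the theorem. Take $h$ with $\int h=1$. Substitute $v=he^{-i\xi\cdot x}$ in \eqref{uni} and $v=h|x|^{d/2}\bar\mu\bar\chi$ in \eqref{hyp}. The right sides become $c_\xi$ and $c_\chi$. The left sides are averages of $\phi_v$ over compact sets, and $v$ has the required form with $T=|\xi|$ or $T=|\chi|$.

The rest of the paper proves Proposition \ref{vector}. We assume that $T$ is large and write
\begin{equation}\label{range}
T=Y\Lm,\qquad Y\le\Lm\le Y^2.
\end{equation}

\subsubsection{Cutting the vector}
There is a smooth map $x\mapsto g_x$ from $\Omega$ to $G$, with bounds uniform in $F$, such that
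\begin{equation}\label{osc}
g_x(0)=x,\qquad F(g_xu)=F(x)+u_1+O(|u|^3).
\end{equation}
For a linear phase take $g_x=n_xm$, where $m$ is a rotation with $m\one=e$. For the other phases we use $\bar n_\te u=u+|u|^2\te-2(u\cdot\te)u+O(|u|^3)$. It gives $\log|\one+\bar n_{-\one/2}u|=u_1+O(|u|^3)$, and for $d=2$ also $\log(1+\bar n_{-\one/2}u)=u+O(|u|^3)$. So we can take $g_x=t_xn_\one\bar n_{-\one/2}m$, with a suitable rotation $m$ and a smooth choice of $t_x\in A$ satisfying $t_x\one=x$.

Let $\cI$ be the set of $x\in Y\inv\ZZ^d$ with $|x-\one|\le1/3$. Fix $\psi\in C_c^\infty(\RR^d)$ whose integer translates have sum one. Then $v=\sum_{x\in\cI}v_x$, where $v_x=\psi(Y(\cdot-x))v$. Put $s_x=g_xa_{1/Y}$. By \eqref{osc} and the inequality $T\le Y^3$,
$$\pi(s_x\inv)v_x(u)=Y^{-d/2}w_x(u)e^{i\Lm u_1},$$
where the $w_x$ lie in a fixed bounded subset of $C_c^\infty(\RR^d)$.

\subsubsection{Moving the pieces}
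For $k\in G$ with $k\inv=n_zt\bar n_\te$, $t\in A$, define
$$p(k)=(\te,r,\nu),\qquad r=|t|^{1/2},\quad \nu=|t|\,t\inv\one\in S^{d-1}.$$
The first coordinate of $k\inv y$ is then $z_1+\varphi_{p(k)}(y)$, where
$$\varphi_p(y)=r^2\,\nu\cdot\bar n_\te y .$$
Near $(0,1,\one)$ we use $(\te,r,\nu_2,\dots,\nu_d)\in\RR^{2d}$ as coordinates of $p$. Let $\cQ$ be a sufficiently small fixed cube centered at this point. Let $U$ be a compact neighborhood of the identity on which $p(k)\in\cQ$ and $|z|\le1$.

We give $X$ the metric induced by a left invariant Riemannian metric on $G$. The points $\G g_0s_x$ lie within distance $O(\log Y)$ of a fixed point. The part of a cusp between the heights $2^i$ and $2^{i+1}$ lies in the image of a left translate of a fixed compact set. Hence our points are covered by $O(\log Y)$ sets $\G o_jU$, $o_j\in G$. Accordingly we partition $\cI$ into sets $\cI_j$ such that
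\begin{equation}\label{move}
g_0s_x=\gamma_xo_jk_x,\qquad\gamma_x\in\G,\ k_x\in U\qquad(x\in\cI_j).
\end{equation}
We write $p_x=p(k_x)=(\te_x,r_x,\nu_x)$. By automorphy,
\begin{equation}\label{sum}
\phi_v(g_0)=Y^{-d/2}\sum_j\phi_{u_j}(o_j),\qquad u_j=\sum_{x\in\cI_j}\tilde w_x\,e^{i\Lm\varphi_{p_x}}.
\end{equation}
Here the $\tilde w_x$ again lie in a fixed bounded subset of $C_c^\infty(\RR^d)$.

Fix a real $w\in C_c^\infty(\RR^d)$ equal to one on the supports of all $\tilde w_x$. It can be chosen before we shrink $\cQ$. Define the matrix coefficient
$$\cG(p,p')=\int w(y)^2e^{i\Lm(\varphi_p(y)-\varphi_{p'}(y))}dy.$$

\begin{proposition}\label{gram}
There is $\dl_1=\dl_1(\G)\in(0,1)$ such that for every $j$ and all complex numbers $|\epsilon_x|\le1$,
$$\sum_{x,x'\in\cI_j}\epsilon_x\bar\epsilon_{x'}\,\cG(p_x,p_{x'})\ll Y^d+Y^{2d}\Lm^{-d/2-\dl_1}.$$
\end{proposition}

\subsubsection{Proof of Proposition \ref{vector}}
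We assume Proposition \ref{gram}. Expand $\tilde w_x$ in a Fourier series on a large cube, $\tilde w_x(y)=w(y)\sum_n\epsilon_{x,n}e^{in\cdot y}$. The coefficients decay rapidly in $n$, uniformly in $x$. The triangle inequality in $n$ shows that $\|u_j\|_2^2$ satisfies the bound of Proposition \ref{gram}. Lemma \ref{hecke} applies to $u_j$ because $Y\le\Lm$. So \eqref{sum} gives
$$|\phi_v(g_0)|\ll T^\eps\big(\Lm^{d/2}+T^{d/2}\Lm^{-d/4-\dl_1/2}\big).$$
The two terms agree for $\Lm=T^{2d/(3d+2\dl_1)}$, which satisfies \eqref{range}. The resulting exponent $d^2/(3d+2\dl_1)$ is smaller than $d/3$. \qed

\section{Asymptotic of the matrix coefficient}
For $p=(\te,r,\nu)$ and $p'=(\te',r',\nu')$ in $\cQ$ with $\te\ne\te'$, we put
$$D=\te'-\te,\qquad\Dl(p,p')=|D|,\qquad\nu^*=R_D\nu',\qquad b(p,p')=|\nu-\nu^*|,$$
\begin{equation}\label{Phi}
\Phi_\pm(p,p')=-(r^2\nu+r'^2\nu')\cdot\iota D\pm rr'b/\Dl.
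\end{equation}
Both $\Dl$ and $b$ are symmetric in $p,p'$, and $\Dl\le1$. The degenerate pairs are those with small $b$.

\subsection{Stationary phase}

\begin{proposition}\label{kernel}
Suppose that $\Lm\Dl\ge1$. Then
\begin{equation}\label{upper}
|\cG(p,p')|\ll(\Lm\Dl)\inv(1+\Lm\Dl b)^{1-d/2}.
\end{equation}
There are an absolute constant $C_0\ge1$ and functions $B_\pm(p,p')$ such that, in the region $\Dl,b\ge\tau$,
\begin{equation}\label{asymp}
\cG=\Lm^{-d/2}\Big(\sum_\pm B_\pm e^{i\Lm\Phi_\pm}+O(\tau^{-C_0}\Lm^{-1/2})\Big),\qquad|B_\pm|+|\nabla B_\pm|\ll\tau^{-C_0}.
\end{equation}
\end{proposition}

\begin{proof}
We have $\bar n_Dy=\iota D+\Dl^{-2}R_D\,\iota(y+\iota D)$. Indeed, both sides are M\"obius maps which fix $0$, have derivative one there, and have the same pole. Substitute $u=(r/r')\Dl(\bar n_\te y+\iota D)$. Then
$$\varphi_p-\varphi_{p'}=-(r^2\nu+r'^2\nu')\cdot\iota D+\frac{rr'}{\Dl}S(u),\qquad S(u)=\nu\cdot u-\nu^*\cdot\iota u.$$
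Apart from the constant phase, $\cG$ therefore equals
$$\Dl^{-d}\int W\Big(\frac{u-u_0}{\Dl}\Big)e^{i\lambda S(u)}du,\qquad\lambda=\frac{\Lm rr'}{\Dl},\quad u_0=\frac{rD}{r'\Dl}.$$
Here $W$ is a smooth family of test functions parametrized by $\cQ\times\cQ$. On the support of the integrand, $1/2\le|u|\le2$.

Choose orthonormal coordinates in which $\nu+\nu^*=(a,0,\dots)$ and $\nu-\nu^*=(0,b,\dots)$. Then $a^2+b^2=4$. For $u=e^\sigma\hat u$ with $|\hat u|=1$ we get
$$S=a\hat u_1\sinh\sigma+b\hat u_2\cosh\sigma.$$
The vector $(a\sinh\sigma,b\cosh\sigma)$ has squared length $b^2+4\sinh^2\sigma$. Hence for $b>0$ the critical points are $u_\pm=\pm(\nu-\nu^*)/b$. For $b=0$ they form the set $\sigma=\hat u_1=0$.

Write $(\hat u_2,\dots,\hat u_d)=(1-\hat u_1^2)^{1/2}\omega$ with $\omega=(\omega_2,\dots,\omega_d)\in S^{d-2}$. As a function of $(\sigma,\hat u_1)$, the phase $S$ always has a critical point at the origin, with value $b\omega_2$ and Hessian determinant $-a^2-b^2\omega_2^2$. This determinant equals $-4$ at every critical point of $S$.

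Use a fixed partition of unity on the compact set of $(a,b,u)$. Pieces without critical points contribute $O(\Lm^{-10})$ by integration by parts, since $\lambda\Dl\asymp\Lm$. On the other pieces the Morse lemma with parameters gives coordinates $(y_1,y_2,\omega)$ in which $S=y_1y_2+b\omega_2$. The amplitude $\mathcal W$ has support of diameter $O(\Dl)$, and its derivatives of order $m$ are $O(\Dl^{-m})$. By Parseval's formula, $I(\omega)=\iint\mathcal We^{i\lambda y_1y_2}dy_1dy_2$ satisfies
$$I\ll\lambda\inv,\qquad\partial_\omega I\ll(\lambda\Dl)\inv,\qquad I=2\pi\lambda\inv\mathcal W(0,0,\omega)+O((\lambda\Dl)^{-2}).$$
For $d=2$ we have $\omega=\pm1$, and both claims follow. For $d=3$ it remains to integrate $I(\omega)e^{i\lambda b\omega_2}$ over an arc of length $O(\Dl)$. Van der Corput's lemma bounds the result by $\lambda\inv\min(\Dl,(\lambda b)^{-1/2})$, which gives \eqref{upper}. Stationary phase on the circle gives \eqref{asymp}. In both cases $B_\pm$ is a constant multiple of
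$$(rr'\Dl)^{-d/2}\,b^{1-d/2}\,W((u_\pm-u_0)/\Dl).\qedhere$$
\end{proof}

\section{Geometric side}
From now on we fix $j$, and all indices $x,x'$ belong to $\cI_j$. All bounds are uniform in $j$.

\subsection{Lattice points counting}
We use exponential mixing on $X$ (see \cite{Mo}, \cite{KM}). There is $\kappa=\kappa(\G)>0$ such that, for bounded Lipschitz functions $f_0,f_1$,
\begin{equation}\label{mix}
\int_Xf_0(g)f_1(ga_{1/Y})dg=\int_Xf_0\int_Xf_1+O\big(Y^{-\kappa}\|f_0\|_{\rm Lip}\|f_1\|_{\rm Lip}\big).
\end{equation}
Here $\|\cdot\|_{\rm Lip}$ is the supremum norm plus the Lipschitz constant. We may assume that $\kappa\le1$.

\begin{proposition}\label{count}\
\begin{enumerate}
\item A ball of radius $\rho\ge1/Y$ contains $\te_x$ for $O((Y\rho)^d)$ indices $x$.
\item A ball of radius $\rho\ge Y^{-\kappa/15}$ contains $p_x$ for $O(Y^d\rho^{2d})$ indices $x$.
\end{enumerate}
\end{proposition}

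\begin{proof}
Write $k_x\inv=n_zt\bar n_{\te_x}$ and $k_{x'}\inv=n_{z'}t'\bar n_{\te_{x'}}$. By \eqref{move}, the element $\beta=g_0\inv\gamma_x\gamma_{x'}\inv g_0$ of $g_0\inv\G g_0$ equals $s_xk_x\inv k_{x'}s_{x'}\inv$. Thus
\begin{equation}\label{beta}
\beta=\big(g_xn_{z/Y}t\big)\,\bar n_\vartheta\,\big(g_{x'}n_{z'/Y}t'\big)\inv,\qquad\vartheta=Y(\te_x-\te_{x'}).
\end{equation}
If $|\vartheta|\le1$, then $\beta$ lies in a fixed compact set, so it takes $O(1)$ values. Moreover $\beta x'=x+O(1/Y)$. Hence for each $x'$ there are $O(1)$ such $x$. This proves (1).

For (2) we use Margulis' thickening argument (see \cite{EM}). We may assume that $\rho$ is small. Let $\mathcal E\subset X$ be the set of points $\G o_jkn_z$, where $k\in U$, $p(k)$ lies in the given ball, and $|z|$ is at most a large constant. Since $p(kn_z)=p(k)$ and $p$ is a submersion, the $2\rho$-neighborhood of $\mathcal E$ has volume $O(\rho^{2d})$. Let $0\le f_1\le1$ be supported there and equal to one on the $\rho$-neighborhood, with $\|f_1\|_{\rm Lip}\ll1/\rho$.

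Let $d'=\dim A\bar N\le7$, and let $m$ run over the ball of radius $c\rho$ around the identity in $A\bar N$, with $c$ small. The map $(y,m)\mapsto g_0g_ym$, $y\in\Omega$, is an embedding with Jacobian $\asymp1$. Take a bump function on $G$ equal to one on its image and supported within distance $\rho$ of it. Its sum $f_0$ over $\G$ satisfies $\int f_0\ll\rho^{d'}$ and $\|f_0\|_{\rm Lip}\ll1/\rho$.

Suppose that $p_x$ lies in the ball and that $|y-x|<1/(2Y)$. Then $g_x\inv g_y$ is within $O(1/Y)$ of the identity. Hence $g_yma_{1/Y}=s_xn_zm'$, where $z=O(1)$ and $m'$ is within $\rho$ of the identity. So $f_1(g_0g_yma_{1/Y})=1$. Each such $x$ therefore contributes $\gg Y^{-d}\rho^{d'}$ to the left side of \eqref{mix}. The right side is $O(\rho^{d'+2d}+Y^{-\kappa}\rho^{-2})$. Since $d'+2d+2\le15$, we get (2).
\end{proof}

\subsubsection{Separation in dimension four}
Let $d=3$ and $M=Y^{1/30}$. Let $C_1$ be a large constant. We call $x$ \emph{exceptional} if there is $x'$ with
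$$C_1/Y<|\te_x-\te_{x'}|\le M/Y,\qquad|\nu_x-\nu_{x'}|\le M/Y.$$
By Proposition \ref{count}(1), a set of diameter $M/Y$ contains $(\te_x,\nu_x)$ for only $O(1)$ non-exceptional $x$.

\begin{lemma}\label{exc}
The number of exceptional $x$ is $O(Y^3M^{-3})$.
\end{lemma}

\begin{proof}
The Lie algebra of $G$ consists of the conformal vector fields on $\RR^3$, which are polynomials of degree at most two. Put $Z=e$ if $F$ is linear, and $Z(y)=y$ otherwise. This field is conformal and parallel to $\nabla F$, and $|Z|\asymp1$ on $\Omega$. If $fZ$ is conformal on an open set, then $\nabla f\otimes Z+Z\otimes\nabla f$ is a scalar matrix of rank at most two, and so $\nabla f=0$. Thus the map $Z'\mapsto Z\times Z'$ has kernel $\RR Z$ on the Lie algebra. By compactness,
\begin{equation}\label{cross}
\|Z'\|\ll\|Z\times Z'\|+|Z'(y)|\qquad(y\in\Omega).
\end{equation}

Let $x,x'$ be as in the definition. Write \eqref{beta} as $\beta=g\bar n_\vartheta\tilde g\inv$, where $g$ and $\tilde g$ are bounded. Let $Z'=\beta_*Z$. The field $(\tilde g\inv)_*Z$ is bounded, and its value $c$ at $0$ has $|c|\asymp1$. Under $\iota$ the constant field $c$ becomes $|y|^2R_yc$, fields vanishing at $0$ become fields of degree at most one, and $\bar n_\vartheta$ becomes the translation by $\vartheta$. Hence $\|Z'\|\asymp|\vartheta|^2$ if $C_1$ is large.

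Put $y=g(0)=x+O(1/Y)$ and $y'=\tilde g(0)=x'+O(1/Y)$. Then $\beta y'=y$ and
$$\beta'(y')=g_x'(0)\,tt'^{-1}\,g_{x'}'(0)\inv+O(1/Y).$$
By \eqref{osc}, $g_x'(0)\one$ is parallel to $Z(x)$, and likewise at $x'$. The condition on $\nu_x-\nu_{x'}$ shows that $tt'^{-1}\one$ is parallel to $\one$ up to $O(M/Y)$. Since $Z'(y)=\beta'(y')Z(y')$, we obtain
$$|Z'(y)|\ll1,\qquad|(Z\times Z')(y)|\ll M/Y.$$
For large $C_1$, \eqref{cross} gives $\|Z\times Z'\|\ge1$. So the polynomial $(Z\times Z')/\|Z\times Z'\|$, which depends only on $\beta$ and has degree at most three, is $O(M/Y)$ on the ball of radius $1/Y$ around $x$. The subset of $\Omega$ where it is this small has measure $O((M/Y)^{1/3})$.

Each $\beta$ thus accounts for $O(Y^3(M/Y)^{1/3})$ exceptional $x$. Since $|\vartheta|\le M$, the element $\beta$ moves a base point of $\mathbb H^4$ by at most $2\log M+O(1)$. There are $O(M^6)$ such lattice elements. Finally, $M^6(M/Y)^{1/3}\le M^{-3}$.
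\end{proof}

\subsection{Degenerate pairs}
Let $E(\Dl,b)$ be the number of pairs $(x,x')$ with $\Dl\le\Dl(p_x,p_{x'})\le2\Dl$ and $b(p_x,p_{x'})\le b$.

\begin{proposition}\label{edges}
For $\Dl\ge1/Y$ and $b\ge1/(Y\Dl)$ we have
\begin{equation}\label{E1}
E(\Dl,b)\ll Y^{2d}\Dl^db^{(d-1)/2}\log Y.
\end{equation}
If $d=3$ and $\Dl\ge1/M$, then moreover
\begin{equation}\label{E2}
E(\Dl,M/Y)\ll Y^5\Dl^{3/2}M^{-1/2}\log Y.
\end{equation}
\end{proposition}

\begin{proof}
Let $\mathcal K$ be the supremum of $E(\Dl,b)/(Y^{2d}\Dl^db^{(d-1)/2})$ over the stated range. It is finite. Fix $\Dl\le1$ and $b\le2$ in this range, and regard the pairs counted by $E(\Dl,b)$ as the edges of a graph.

We first bound the number of common neighbors of two vertices $p=(\te,r,\nu)$ and $p'=(\te',r',\nu')$. Put $\rho=|\te-\te'|/\Dl$ and $b'=b(p,p')$. We may assume that $\rho\le4$, and we suppose for now that $\rho>b$. Let $(\te'',r'',\nu'')$ be a common neighbor, and put $y=\te''-\te$, $y'=\te''-\te'$. Both $R_y\nu$ and $R_{y'}\nu'$ lie within $b$ of $\nu''$. With $D=y-y'$ we have
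$$R_yR_{y'}R_D=R_u,\qquad u=\Dl(\iota y-\iota D).$$
To see this, take a complex coordinate in a plane containing $y$ and $y'$. There $R_y(z)=-(y/\bar y)\bar z$, and $u$ is a real multiple of $y\bar y'D$. It follows that $|\nu-R_u\nu^*|\le2b$. In the coordinates used in the proof of Proposition \ref{kernel},
$$|\nu-R_u\nu^*|^2=4\hat u_1^2+b'^2(1-\hat u_1^2-\hat u_2^2).$$
Now $|u|=\Dl|y'|/(|y||D|)\asymp1/\rho$. Hence $|u_1|\ll b/\rho$, and for $d=3$ also $|u_3|\ll b/(\rho b')$. The point $u$ lies in a fixed unit ball, and $y/\Dl$ is a Lipschitz function of $u$. So the possible $\te''$ are covered by
\begin{equation}\label{cover}
O\Big(b^{-d}\,\frac b\rho\,\min\Big(1,\frac b{\rho b'}\Big)^{d-2}\Big)
\end{equation}
balls of radius $b\Dl$. Each ball contains $O((Yb\Dl)^d)$ vertices, by Proposition \ref{count}(1).

We sum over $p,p'$. There are $O(Y^d(Yb\Dl)^d)$ pairs with $\rho\le b$, and for these we use $O(b^{-d})$ balls. We group the other pairs according to dyadic values of $\rho\ge b$ and of $b'\ge b/\rho$, putting all smaller $b'$ in the lowest group. A group has $O(\mathcal KY^{2d}(\rho\Dl)^db'^{(d-1)/2})$ pairs. For $d=2,3$,
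$$\sum_{\rho,b'}\rho^d\,b'^{(d-1)/2}\,\frac b\rho\Big(\frac b{\rho b'}\Big)^{d-2}\ll b^{d-1}\log Y.$$
Therefore
\begin{equation}\label{deg}
\sum_x\deg(x)^2\ll Y^{3d}\Dl^{2d}b^{d-1}(1+\mathcal K\log Y).
\end{equation}
By the Cauchy--Schwarz inequality, $E(\Dl,b)^2\ll Y^d\sum\deg(x)^2$. This gives $\mathcal K^2\ll1+\mathcal K\log Y$, and \eqref{E1} follows.

Now let $d=3$ and $b=M/Y$. Within one of the balls of radius $b\Dl$, the vector $R_y\nu$ varies by $O(b)$, and hence so does $\nu''$. The ball thus contains $O(1)$ non-exceptional common neighbors, in place of $O((M\Dl)^3)$. So the part of \eqref{deg} over non-exceptional $x$ gains a factor $(M\Dl)^{-3}$. For exceptional $x$, Lemma \ref{exc} gains a factor $M^{-3}$ in the Cauchy--Schwarz inequality. Altogether \eqref{E1} improves by $(M\Dl)^{-3/2}$, which is \eqref{E2}.
\end{proof}

\begin{corollary}\label{near}
Let $0<\tau\le1$. The sum of $|\cG(p_x,p_{x'})|$ over the pairs with $\Dl\le\tau$ or $b\le\tau$ is
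$$\ll Y^d+Y^{2d}\Lm^{-d/2}\big(\tau^{1/2}+Y^{-1/60}\big)\log Y.$$
\end{corollary}

\begin{proof}
The pairs with $\Dl\le1/Y$ contribute $O(Y^d)$. We split the others dyadically in $\Dl$. Put $b_0=1/(Y\Dl)$ if $d=2$, and $b_0=\max(1/(Y\Dl),M/Y)$ if $d=3$. By \eqref{upper} and \eqref{E1}, a dyadic range of $b\ge b_0$ contributes
$$\ll Y^{2d}\Lm^{-d/2}\Dl^{d/2}b^{1/2}\log Y.$$
These terms sum to the term with $\tau^{1/2}$.

For $b\le b_0$ we use $|\cG|\ll(\Lm\Dl)\inv$. If $d=2$, \eqref{E1} gives the total $O(Y^{7/2}\Lm\inv\log Y)$. If $d=3$, we use \eqref{E1} for $\Dl<1/M$ and \eqref{E2} otherwise, and get $O(Y^5\Lm\inv M^{-1/2}\log Y)$. This is sufficient because $\Lm\le Y^2$.
\end{proof}

\section{Cancellation}

\subsection{A bilinear estimate}
Proposition \ref{count}(2) controls the points $p_x$ only at a scale much larger than $1/\Lm$. We show that this is enough. Let $\Phi$ be either of the phases \eqref{Phi}.

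\begin{proposition}\label{bil}
For $0<\eta\le1/4$ there is $\dl_0\in(0,1/2)$ with the following property. Let $Q,Q'\subset\cQ$ be cubes of side $\ell\ge\Lm^{-\dl_0}$ such that $\Dl,b\ge\ell^{1/2}$ on $Q\times Q'$. Let $m$ and $m'$ be complex measures on $Q$ and $Q'$ whose variation on each cube of side at least $\Lm^{-\eta}$ is at most the volume of that cube. Then
$$\iint e^{i\Lm\Phi(p,q)}dm(p)\,dm'(q)\ll_\eta\Lm^{-\dl_0}\vol(Q)\vol(Q').$$
\end{proposition}

The idea is to replace $\Phi(\cdot,q)$ by a signed sum of many such functions. By the pigeonhole principle we make this sum almost constant on a very small cube. It still oscillates on a larger cube. At some intermediate scale it then oscillates slowly enough for the hypothesis on $m$ to detect it.

We use van der Corput's estimate for real polynomials of degree at most $k$ \cite[Proposition 2.1]{SW}: on a unit cube containing the origin,
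\begin{equation}\label{vdc}
\int e^{iP(y)}dy\ll_k\|P\|^{-1/k},
\end{equation}
where $\|P\|$ is the largest modulus of a non-constant coefficient.

\subsubsection{Parameters}
Put
$$j_0=\lceil10/\eta\rceil,\qquad H=2(j_0+1)^6,\qquad s=\lceil2H/\eta\rceil.$$
Let $L$ be an integer, large in terms of these numbers, and put
$$K=\lceil\Lm^{1/L}\rceil,\quad J=\lfloor\eta L\rfloor-2,\quad j_1=\lfloor J/2\rfloor,\quad k=\lceil(L+2)/j_0\rceil,\quad n=j_1-j_0.$$
For large $L$ we have $n\ge1$ and
\begin{equation}\label{par}
j_0j_1\ge L+2,\qquad j_1+k+2\le J,\qquad k\ge2s+1,\qquad Js\ge HL+1.
\end{equation}
We take $\dl_0=1/(4nskL)$, so that $\ell\ge1/K$. We may assume that $K$ is large. Implied constants depend only on $\eta$.

The cubes of generation $i$ are obtained by dividing $Q$ or $Q'$ into equal cubes of side $\ell K^{-i}$. Those of generation $J$ have side at least $\Lm^{-\eta}$. By adding mass to $|m|$ we can write $dm=\vol(Q)\,\epsilon\,d\PP$. Here $|\epsilon|\le1$, and $\PP$ is a probability measure giving equal mass to all cubes of generation $J$. We do the same on $Q'$. Expectations refer to these measures. It suffices to show that
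$$\mathcal B=\EE_q\big|\EE_p\,\epsilon(p)e^{i\Lm\Phi(p,q)}\big|\ll K^{-1/(4nsk)}.$$

\subsubsection{H\"older's inequality}
Let $Q_i(p_0)$ be the cube of generation $i$ containing $p_0\in Q$. Let $\mathcal M_i(p_0,q)$ be the mean of $\epsilon e^{i\Lm\Phi(\cdot,q)}$ over this cube. For fixed $q$ this is a martingale. Applying Jensen's inequality to one generation at a time, starting from the last, we get
$$\mathcal B^{2n}\le\EE_{p_0}\EE_q\prod_{j_0\le i<j_1}|\mathcal M_i(p_0,q)|^2.$$
Let $\bp$ consist of independent random points $p_i,p_i'\in Q_i(p_0)$, $j_0\le i<j_1$, and put $\mathcal L_\bp f=\sum_i(f(p_i)-f(p_i'))$. For $\bq=(q_1,\dots,q_s)\in Q'^s$ put $f_\bq=\Lm\sum_l\Phi(\cdot,q_l)$. We expand the product, take the mean over $q$ inside, discard the weights $\epsilon$, and raise to the power $s$. This gives
\begin{equation}\label{holder}
\mathcal B^{2ns}\le\EE_{p_0}\EE_\bp\big|\EE_\bq\,e^{i\mathcal L_\bp f_\bq}\big|.
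\end{equation}

Fix $p_0=(\te_0,r_0,\nu_0)$. Let $\te_l$ be the first component of $q_l$. We call $\bq$ \emph{good} if the numbers $\nu_0\cdot\te_l$ are $\ell/K$-separated. This fails with probability $O(1/K)$.

Put $c_\al(f)=\ell^{|\al|}\partial^\al f(p_0)/\al!$. Since $\Dl,b\ge\ell^{1/2}$, we have
\begin{equation}\label{der}
\ell^{|\al|}|\partial^\al f_\bq|\ll_\al\Lm\ell^{-1/2}\le K^{L+1}\quad\text{on }Q.
\end{equation}
Divide the good tuples into classes $\mathcal C$ according to the integer parts of $c_\al(f_\bq)$ for $1\le|\al|\le j_0$. There are $O(K^{HL})$ classes. We discard those of probability zero. By the Cauchy--Schwarz inequality,
\begin{equation}\label{classes}
\Big(\EE_\bp\Big|\int_{\rm good}e^{i\mathcal L_\bp f_\bq}d\PP(\bq)\Big|\Big)^2\le\sum_{\mathcal C}\frac1{\PP(\mathcal C)}\int_{\mathcal C}\int_{\mathcal C}\Psi(f_\bq-f_{\bq'})\,d\PP(\bq')\,d\PP(\bq),
\end{equation}
where
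$$\Psi(f)=\prod_{j_0\le i<j_1}\big|\EE\big(e^{if}\,\big|\,Q_i(p_0)\big)\big|^2\le1.$$
Let $\bq,\bq'$ lie in one class, let $f=f_\bq-f_{\bq'}$, and put
$$\|f\|_i=\max_{1\le|\al|\le k}|c_\al(f)|K^{-i|\al|}.$$
We have $|c_\al(f)|\le1$ for $1\le|\al|\le j_0$. Together with \eqref{der} and \eqref{par}, this gives $\|f\|_{j_1}<K$.

\subsubsection{The case $\|f\|_{j_0}\ge K$}
Take the largest $i$ with $\|f\|_i\ge K$. Then $j_0\le i<j_1$ and $K\le\|f\|_i<K^{k+1}$. Write the points of $Q_i(p_0)$ as $p_0+\ell K^{-i}y$. By \eqref{der} and the choice of $k$, we have there $f=P(y)+O(1/K)$, where $\deg P\le k$ and $\|P\|=\|f\|_i$. On a cube of generation $J$, the polynomial $P$ varies by $O(K^{k+1+i-J})=O(1/K)$. So we can replace $\PP$ by Lebesgue measure with an error $O(1/K)$. Now \eqref{vdc} gives $\Psi(f)\ll K^{-1/k}$. These pairs contribute $O(K^{-1/k})$ to \eqref{classes}.

\subsubsection{The case $\|f\|_{j_0}<K$}
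We show that this is rare. Let $\zeta_l\in\CC$ satisfy $\Re\zeta_l=\nu_0\cdot(\te_l-\te_0)$ and $|\zeta_l|=|\te_l-\te_0|$. At $p=(\te_0+t\nu_0,r,\nu_0)$, the phase $\Phi(p,q_l)$ is a quadratic polynomial in $r$ with leading coefficient
$$-\nu_0\cdot\iota(\te_l-\te_0-t\nu_0)=-\Re\frac1{\zeta_l-t}=-\sum_{a\ge1}t^{a-1}\Re\zeta_l^{-a}.$$
Put $z_l=\ell/\zeta_l$, so that $|z_l|\le1$. Define $\te_l'$ and $z_l'$ from $\bq'$ in the same way. For $a\le2s$, the coefficient of $(r-r_0)^2t^{a-1}$ in $f$ is controlled by $\|f\|_{j_0}$, because $k\ge2s+1$. With $B=2+j_0(2s+1)$ we obtain
$$\sum_l(z_l^a+\bar z_l^a)-\sum_l(z_l'^a+\bar z_l'^a)\ll K^{B-L}\qquad(1\le a\le2s).$$
By Newton's identities, the monic polynomials with roots $z_l,\bar z_l$ and with roots $z_l',\bar z_l'$ have coefficients differing by $O(K^{B-L})$. Evaluate them at $z_i'$. Both $|z_i'-z_l|$ and $|z_i'-\bar z_l|$ are at least $K\inv|\nu_0\cdot(\te_i'-\te_l)|$. Hence
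$$\prod_l|\nu_0\cdot(\te_i'-\te_l)|^2\ll K^{B+2s-L}.$$
Since $\bq$ is good, $|\nu_0\cdot(\te_i'-\te_l)|\ge K^{-2}/2$ for all but at most one $l$. So for every $i$,
$$\min_l|\nu_0\cdot(\te_i'-\te_l)|\ll K^{(B+6s-L)/2}\le\ell K^{-J}.$$
The last inequality holds for large $L$, as $J\le L/4$. Thus each $q_i'$ lies in one of $s$ slabs determined by $\bq$, and each slab has probability $O(K^{-J})$. For fixed $\bq$, the set of such $\bq'$ has probability $O(K^{-Js})$. These pairs contribute $O(K^{HL-Js})=O(1/K)$ to \eqref{classes}.

The two cases and \eqref{holder} give $\mathcal B^{4ns}\ll K^{-1/k}$. This proves Proposition \ref{bil}. \qed

\subsection{Proof of Proposition \ref{gram}}
Let $\eta=\kappa/30$, and let $\dl_0$ be given by Proposition \ref{bil}. Divide $\cQ$ into equal cubes of side $\ell\in[\Lm^{-\dl_0},2\Lm^{-\dl_0}]$, and put $\tau=\ell^{1/(C_0+3)}$.

Consider a pair of cubes $Q,Q'$ such that $\Dl,b\ge\tau$ throughout $Q\times Q'$. In \eqref{asymp} we replace $B_\pm$ by constants of size $O(\tau^{-C_0})$. The total error in $\cG$ is $O(\Lm^{-d/2}\tau^3)$. Since $\Lm^{-\eta}\ge Y^{-\kappa/15}$, Proposition \ref{count}(2) shows that the measure with masses $cY^{-d}\epsilon_x$ at the points $p_x\in Q$ satisfies the hypothesis of Proposition \ref{bil}, for a small constant $c$. The same is true on $Q'$. So this pair of cubes contributes
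$$\ll Y^{2d}\Lm^{-d/2}\,\tau^3\,\vol(Q)\vol(Q'),$$
and all such pairs together contribute $O(Y^{2d}\Lm^{-d/2}\tau^3)$.

For any other pair of cubes, either $\Dl\le2\tau$ throughout or $b\le2\tau$ throughout, because $\ell\le\tau^3$ and $b$ is $O(1/\tau)$-Lipschitz where $\Dl\ge\tau$. These pairs are covered by Corollary \ref{near}. The whole sum is therefore
$$\ll Y^d+Y^{2d}\Lm^{-d/2}\big(\tau^{1/2}+Y^{-1/60}\big)\log Y.$$
By \eqref{range}, the last two factors are together $O(\Lm^{-\dl_1})$, with $\dl_1>0$ depending only on $\kappa$. This proves Proposition \ref{gram}, and with it Theorem \ref{main}. \qed

\end{document}
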